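# Every regular language has generalized star height at most two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every regular language has a regular expression with complement in which stars are nested at most two deep. The best previous bound was three. The main new tool shows that every finite table can be realized as a table of difference sets in a finite cyclic group.

## 1. Introduction

A *generalized regular expression* over a finite alphabet $A$ is built from finite sets of words by union, complement in $A^*$, concatenation and star. Its *height* is the nesting depth of its stars. The *generalized star height* of a regular language is the least height of an expression for it.

Eilenberg's variety theory, which Uramoto [1] recasts as a duality, aims to classify hierarchies of regular languages by means of finite monoids. Its founding result is Schützenberger's theorem that a language has height zero exactly when its syntactic monoid is aperiodic [2]. Determining what lies above height zero is the generalized star-height problem, the first on Brzozowski's list [3].

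**Previous results.** Without complement, the height is unbounded [4]. With complement, height at most one is known for special families. These include the languages recognized by commutative groups (Henneman [5]), by nilpotent groups of class two (Pin, Straubing and Thérien [6]), and by Rees matrix semigroups over commutative groups (Bourne and Ruškuc [7]). The first bounds valid for all regular languages, namely thirteen, four and three, appeared in OpenAI preprints of September 2026 [8, 9]. To my knowledge three is the best previous bound.

**Theorem A.** *Every regular language over a finite alphabet has generalized star height at most two. The expression can be chosen so that every star occurring inside another star is applied to a finite set of words.*

So the hierarchy has at most the three levels 0, 1 and 2. The bound is optimal unless every regular language has height at most one. I do not decide whether one star always suffices.

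The proof uses the following result, which seems to be new.

**Theorem B (universal clock).** *Let $\mathcal T,\Sigma$ be finite nonempty sets and let $q\ge1$. There are an integer $d$ coprime to $q$, a map $h:\mathbb Z/d\to\Sigma$, and sets $P_\tau,Q_F\subseteq\mathbb Z/d$ such that*
$$Q_F-P_\tau=h^{-1}(F(\tau))\qquad\text{for all }\tau\in\mathcal T\text{ and }F:\mathcal T\to\Sigma .$$
*The integer $d$ is bounded by an elementary function of $|\mathcal T|$, $|\Sigma|$ and $q$.*

Here "elementary" means bounded by a tower of exponentials of fixed height.

**Method and credit.** I use the framework of [8, 9]. A word is parsed into pieces called episodes, each acting on a vector space by an affine map. An expression cuts an episode in two, and the position of the cut carries the state across. The following ideas also come from those papers:

- the split identity and the recovery of linear parts;
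- hiding the product that crosses a cut, by the local lemma;
- moving a cut through a periodic stretch;
- decoding exceptional episodes at earlier cuts.

The versions needed here are all proved below.

In [8], one star counts inside periodic stretches, a second handles sequences of exceptional episodes, and a third handles the rest. We arrange that only *finitely many* episodes are exceptional. The first two stars then sit side by side instead of being nested.

This requires a cutting procedure that never fails on a long episode. Theorem B removes exceptional clock values. Lemma 5 removes failures at a boundary that precedes a long periodic stretch. Failures caused by the positions of markers are removed by indexing the affine correction by the sequence of gaps between markers.

## 2. Splitting a computation

Fix a morphism $\varphi:A^*\to M$ to a finite monoid. It suffices to treat the languages $\varphi^{-1}(g)$. Fix $q\geq 1$ such that $g^q$ is idempotent for all $g\in M$.

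Let $V$ be the $\mathbb F_2$-vector space with basis $M$, on which $M$ acts by right multiplication. Write $v\cdot w$ for $v\varphi(w)$. Write $w[i,j)$ for the factor of $w$ in positions $i,\dots,j-1$.

Boolean operations and concatenation do not increase height. Neither do left quotients by words, by the usual rules such as $a^{-1}(X^*)=(a^{-1}X)X^*$.

Let $E\subseteq A^+$ be a prefix code, and let each $e\in E$ carry a self-map $\Psi_e$ of a finite set. Composition in reading order defines $\Psi_w$ for $w\in E^*$. For $I\subseteq E$ put
$$I^*_{u,v}=\{w\in I^*:\Psi_w(u)=v\}.$$

**Lemma 1.** *Let $I\subseteq E$, and suppose that languages $X_u,Y_v$ satisfy:*

**(S)** *If $x\in X_u$, $w\in Y_v$, and $xw$ is a prefix of a word of $E^*$, then $xw\in E^*_{u,v}$.*

**(C)** *If $e\in E\setminus I$, then $e\in X_uY_{\Psi_e(u)}$ for every $u$.*

*Then*
$$E^*_{u,v}=E^*\cap\Big[I^*_{u,v}\ \cup\ \Big(\bigcup_a I^*_{u,a}X_a\Big)\Big(\bigcup_{b,a}Y_bI^*_{b,a}X_a\Big)^{*}\Big(\bigcup_bY_bI^*_{b,v}\Big)\Big].$$

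*Proof.* For "$\subseteq$", cut every factor outside $I$ as in (C), using the current state.

For "$\supseteq$", pair each $X$-factor with the following $Y$-factor, and read from left to right. Since $E$ is a prefix code, deleting a prefix in $E^*$ from a word of $E^*$ leaves a word of $E^*$. So (S) applies to each pair in turn, and the subscripts are the actual states. ∎

Suppose the maps are affine, with linear parts $T_w$. Then
$$\{w\in E^*:uT_w=v\}=\bigcup_b\big(E^*_{0,b}\cap E^*_{u,v+b}\big).\tag{1}$$
We may therefore choose the translation parts freely, at no cost in height.

## 3. Combinatorial tools

### 3.1 Petals

Let $\mathcal X,\Sigma$ be finite sets. An *$(m,k)$-task* consists of:

- a centre $x\in\mathcal X$;
- pairwise disjoint *petals* $U_1,\dots,U_m\subseteq\mathcal X\setminus\{x\}$, each of size at most $k$;
- for each possible value at $x$, a *required value* in $\Sigma$ at every point of the petals.

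A function $f:\mathcal X\to\Sigma$ *solves* the task if, on at least one petal, it takes the values required for $f(x)$.

**Lemma 2.** *Consider a family of $(m,k)$-tasks in which each point occurs in at most $\Delta$ tasks. If*
$$3\Delta(km+1)(1-|\Sigma|^{-k})^{m-k}\le1,$$
*then any assignment of values to at most $k$ points extends to a function solving all the tasks.*

*Proof.* Choose the unassigned values independently and uniformly. In each task at least $m-k$ petals avoid the assigned points. Conditioning on the centre shows that the task fails with probability at most $(1-|\Sigma|^{-k})^{m-k}$. It shares points with at most $\Delta(km+1)$ tasks, including itself. The Lovász local lemma [10] applies, since the product of these two bounds is at most $1/3$. ∎

### 3.2 Markers with short windows

We use a consequence of the Fine–Wilf theorem [11]. If every factor of length $2\ell$ of a word of length at least $2\ell$ has a period less than $\ell$, then these factors and the whole word have the same least period. Indeed, consecutive factors overlap in at least the sum of their least periods.

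The next lemma is a quantitative form of Krieger's marker lemma [12]. Its proof follows the method of locally consistent parsing [13, 14].

**Lemma 3.** *For every power of two $\ell$ there is a shift-invariant rule marking positions of bi-infinite words over $A$, such that:*

1. *Distinct markers are at distance at least $\ell$.*
2. *Whether $i$ is marked depends only on $w[i-R(\ell),i+R(\ell))$, where $R(\ell)=O(\ell\log^*\ell)$.*
3. *If $w[i,i+2\ell)$ has no period less than $\ell$, some marker is within $5\ell$ of $i$.*
4. *If $j-i\ge12\ell$ and $[i,j]$ contains no marker, then $w[i+5\ell,j-5\ell)$ has a period less than $\ell$.*

*Proof.* Property 4 follows from 3 and the preceding remark. For $\ell=1$, mark every position.

Suppose the rule for $\ell/2$ is given. Call one of its markers $p$ a *candidate* if the window $w[p-5\ell,p+5\ell)$ has no period less than $\ell$. Join candidates at distance less than $\ell$. The resulting graph is a union of paths. Adjacent candidates have different windows, since otherwise their distance would be a period. So the windows properly colour the graph with $|A|^{10\ell}$ colours.

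Apply Cole–Vishkin reduction [13]: each vertex replaces its colour by the index and value of the first bit in which it differs from its right neighbour. A vertex without a right neighbour uses its first bit. The colouring stays proper, and after $O(\log^*\ell)$ rounds it has boundedly many colours. Choose a maximal independent set greedily, one colour at a time, and mark it. This gives 1, and it gives $R(\ell)\le R(\ell/2)+O(\ell\log^*\ell)$, hence 2.

For 3, some factor of length $\ell$ of $w[i,i+2\ell)$ has no period less than $\ell/2$. So there is an old marker in $[i-5\ell/2,\,i+7\ell/2]$. Its window contains $w[i,i+2\ell)$, so it is a candidate. By maximality a new marker lies within $\ell$ of it. ∎

### 3.3 The universal clock

The first step adapts a construction of Haight [15] and Ruzsa [16].

**Lemma 4.** *For a finite set $\mathcal A$ and an integer $q\geq 1$, there are a cyclic group $G$ of order coprime to $q$ and maps $o_\alpha:G\to G$ $(\alpha\in\mathcal A)$ with disjoint images, such that*
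$$a+o_\alpha(a)+o_\beta(a')=a''+2o_\gamma(a'')\quad\Longrightarrow\quad\alpha=\beta=\gamma.\tag{2}$$
*The order of $G$ is elementary in $|\mathcal A|$ and $q$.*

*Proof.* Identify $\mathcal A$ with $\{1,\dots,|\mathcal A|\}$. Take a prime $m_0>\max(q,4^{|\mathcal A|+1})$ and set $o_\alpha\equiv4^\alpha\pmod{m_0}$. This makes the images disjoint.

For $i=0,1$, obtain $m_{i+1}$ from $m_i$ by multiplying by one new odd prime $p>q$ for each triple $(c,c',c'')$ of residues modulo $m_i$ with $c\ne c''$. Modulo this prime, define
$$o_\alpha(a)\equiv\begin{cases}(1-a)/(1+\mathbf 1_{c'=c})&\text{if }a\equiv c\pmod{m_i},\\ -a/(2-\mathbf 1_{c'=c''})&\text{if }a\equiv c''\pmod{m_i},\\ 0&\text{otherwise.}\end{cases}$$
Put $G=\mathbb Z/m_2$. Taking the least available primes gives the size bound.

Suppose the equation in (2) holds. If $a\equiv a''\pmod{m_0}$, then $4^\alpha+4^\beta=2\cdot4^\gamma$, so $\alpha=\beta=\gamma$.

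Otherwise, partition the three symbols $a,a',a''$ by congruence modulo $m_0$, $m_1$ and $m_2$. These partitions get finer, and the first has at least two blocks. So the partitions for $m_i$ and $m_{i+1}$ coincide for some $i\in\{0,1\}$. Take the prime $p$ attached to the residues of $(a,a',a'')$ modulo $m_i$. Symbols that are congruent modulo $m_i$ are then congruent modulo $p$. Substitution shows that the left side of the equation exceeds the right side by $1$ modulo $p$, a contradiction. ∎

**Proof of Theorem B.** Single out an element $0\in\Sigma$. A *type* is a triple $\alpha=(\tau,F,i)$, and its *value* is $F(\tau)$. If the value is $0$, we let $i\in\{1,2\}$. Let $n_0$ be the number of these types. If the value is not $0$, we let $i\in\{1,\dots,n_0+2\}$.

Apply Lemma 4 to the set of types. Let $O\subseteq G$ be the union of the images, and call its elements *offsets*. Each offset $o$ has a unique type, whose first two components we write $\tau_o,F_o$. Say that $a$ *uses* $o$ if $o=o_\alpha(a)$ for some $\alpha$.

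By Erdős [17], there is a tournament $\mathcal W$ on $O(|O|^22^{|O|})$ vertices in which any $|O|$ vertices are all beaten by a single vertex. For each $o\in O$ choose a new prime $m_o>\max(q,|G||\mathcal W|)$ and a surjection $\mathbb Z/m_o\to G\times\mathcal W$. Our cyclic group is
$$\mathbb Z/d=G\times\prod_{o\in O}\mathbb Z/m_o .$$
With the least available primes, $d$ is elementary.

A point $z$ thus has an *address* $b\in G$. For each offset $o$, its coordinate $o$ names an *origin* $a_o\in G$ and a vertex of $\mathcal W$. One offset *beats* another at $z$ if its vertex does. Call $o$ *active* at $z$ if $a_o$ uses $o$ and $o':=a_o+o-b$ lies in $O$. Its *claim* is then $F_o(\tau_{o'})$.

> $(*)$ If $o$ is active at address $b$ and $b+o=a+o_\alpha(a)$ for some $a$, then $o$ has type $\alpha$ and its claim is the value of $\alpha$.

Indeed $a+o_\alpha(a)+o'=a_o+2o$, so both $o$ and $o'$ have type $\alpha$ by (2).

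Call an active offset *special* if it is used by the address and its type has value $0$. There are at most $n_0$ special offsets, and by $(*)$ they all claim $0$. Define $h(z)$ by the first applicable rule.

1. If a special offset beats every active offset with nonzero claim, then $h(z)=0$.
2. If an active offset with nonzero claim beats every active non-special offset with a different claim, then $h(z)$ is its claim.
3. Otherwise $h(z)=0$.

Rule 2 is unambiguous, since two offsets cannot beat each other.

Let $P_\tau$ consist of the points whose address is an offset $o$ with $\tau_o=\tau$, and whose remaining coordinates vanish except possibly for coordinate $o$. Put
$$Q_F=\{t: h(t-p')=F(\tau')\text{ for all }\tau'\in\mathcal T,\ p'\in P_{\tau'}\}.$$
Clearly $Q_F-P_\tau\subseteq h^{-1}(F(\tau))$. Conversely, let $z$ have address $a$ and satisfy $h(z)=F(\tau)$. We must find $p\in P_\tau$ with $z+p\in Q_F$.

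We first choose $\alpha=(\tau,F,i)$ so that, for $o=o_\alpha(a)$, changing coordinate $o$ of $z$ never changes $h$. By $(*)$, whenever $o$ is active at address $a$, it claims $h(z)$.

- Suppose $h(z)=0$. Then $o$ is special whenever it is active, so it has no effect on the condition in rule 2. If rule 1 applies at $z$, choose $i$ so that $o$ differs from one witness; then rule 1 continues to apply. Otherwise the condition in rule 2 fails at $z$ and continues to fail, so either choice works.
- Suppose $h(z)\ne0$. Fix a witness for rule 2. For each special offset, fix an active offset with nonzero claim that it does not beat. Choose $i$ so that $o$ is none of these at most $n_0+1$ offsets. Then rule 1 continues to fail, and the witness for rule 2 remains one.

Now take $p\in P_\tau$ with address $o$, such that coordinate $o$ of $z+p$ names the origin $a$ and a vertex beating all vertices named by $z$. Let $p'\in P_{\tau'}$ have address $o'$, and put $z'=z+p-p'$.

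If $o'=o$, then $\tau'=\tau$ and $z'$ differs from $z$ only in coordinate $o$. Hence $h(z')=F(\tau')$.

If $o'\ne o$, then $z'$ has address $b=a+o-o'$. The offset $o$ is active there, claims $F(\tau')$, and beats every other offset except possibly $o'$. But $b+o'=a+o_\alpha(a)$. So if $o'$ is active, $(*)$ shows that $\tau'=\tau$ and that $o'$ also claims $F(\tau')$. Thus $o$ beats every active offset with a different claim.

If $F(\tau')\ne0$, rule 1 fails and rule 2 gives $F(\tau')$. If $F(\tau')=0$, then either $o$ is special and rule 1 applies, or $o$ prevents rule 2 from applying. In all cases $h(z')=F(\tau')$. ∎

### 3.4 Colouring across a boundary

Given integers $B_1,\dots,B_N\ge10$, put
$$D_j=B_1\cdots B_{j-1},\qquad D=B_1\cdots B_N,\qquad S_j=\{iD_j:|i|\le B_j/10\}.$$
A *tiling* is a partition of $\mathbb Z$ into intervals of length $D$ or $D-1$. Write $\langle y\rangle$ for the distance from $y$ to the first element of its tile.

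**Lemma 5.** *For every finite nonempty set $\mathcal C$ there is $N$, elementary in $|\mathcal C|$, with the following property. For all $B_1,\dots,B_N\ge10$ there are colourings $\chi_0,\chi_1:[0,D)\to\mathcal C$ such that, for every tiling and every $y$:*

(a) *For all $j,j'$, each of $\chi_0\langle\cdot\rangle$ and $\chi_1\langle\cdot\rangle$ takes at most $8000$ values on $y+S_j+S_{j'}$.*

(b) *For every $c\in\mathcal C$ there is $j$ such that all $y'\in y+S_j$ satisfy $\chi_1\langle y'\rangle=\chi_1\langle y\rangle$, and those outside the tile of $y$ also satisfy $\chi_0\langle y'\rangle=c$.*

*Proof.* Write residues modulo $D$ in mixed radix, with digit $j$ in $[0,B_j)$. Sort the values of digit $j$ into four classes: $0$; $B_j-1$; the other values below $B_j/2$; and the rest. The *cell* of a residue is its list of classes. The colourings will depend only on cells.

Call two cells *$j$-adjacent* if they contain residues differing by an element of $S_j$. Adding such an element leaves the lower digits alone. It affects the higher digits only through a carry or a borrow, and the cell determines the effect of each on their classes up to two possibilities. So a cell is $j$-adjacent to at most $4\cdot5=20$ cells, including itself. A carry or borrow changes the class of digit $j$. Hence distinct $j$-adjacent cells first differ in place $j$.

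If $|s|\le D/5$, then
$$\langle y+s\rangle\equiv\langle y\rangle+\epsilon+s\pmod D\quad\text{with }\epsilon\in\{0,\pm1\}\subseteq S_1.$$
Here $\epsilon=1$ if we leave a short tile to the right, $\epsilon=-1$ if we enter a short tile to the left, and $\epsilon=0$ otherwise. This proves (a), since $20^3=8000$.

For a cell $\Gamma$, let $U_j(\Gamma)$ consist of the cells that are $j$-adjacent to, and distinct from, some cell $1$-adjacent to $\Gamma$. Let $\langle y\rangle$ have cell $\Gamma$, and let $s\in S_j$.

If $y+s$ is in the tile of $y$, the cell of $\langle y+s\rangle$ is $\Gamma$ or lies in $U_j(\Gamma)$. If $y+s$ is in another tile, that cell lies in $U_j(\Gamma)$. Indeed, either adding $s$ to $\langle y\rangle+\epsilon\in[0,D)$ causes a carry or borrow, or $\langle y\rangle+\epsilon=-1$ and digit $j$ drops from $B_j-1$.

Each $U_j(\Gamma)$ has at most $400$ elements. By the remark on first differences, a cell lies in at most $20$ of the sets $U_1(\Gamma),\dots,U_N(\Gamma)$. So we can choose $m=\lfloor(N-20)/8000\rfloor$ of them that are disjoint and avoid $\Gamma$.

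Use these as the petals of a task with centre $\Gamma$, one task for each $c$. The required value of $(\chi_0,\chi_1)$ on the petals is $(c,\chi_1(\Gamma))$. Each cell occurs in at most $|\mathcal C|(400N+1)$ tasks. Lemma 2 gives (b) for a suitable elementary $N$. ∎

## 4. Episodes

### 4.1 The fine scale and the correction functions

Let $\ell$ be a large power of two, to be fixed in §4.2. Call its markers *fine*. Take their window radius to be $R=C\ell$, where $C\ge20$ is an integer and $C=O(\log^*\ell)$. Put
$$\varepsilon=\lfloor\ell/(10C)\rfloor,\qquad\Lambda=4R,\qquad\kappa=1000C^2 .$$
For large $\ell$ we have $\kappa\varepsilon\ge50R$.

Call a quantity *small* if it is bounded by an elementary function of $C$, with $A$ and $M$ fixed. Any given small quantity is less than $\varepsilon$ once $\ell$ is large.

Let $m$ be an integer chosen below, and put
$$n=2\kappa m,\qquad K=10\kappa m,\qquad k=(10\kappa|M|)^{\kappa+1}.$$
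An *entry* is a pair in $M\times\{0,\dots,K\}$, whose second component is its *weight*. The entry of a word $w$ is
$$\big(\varphi(w),\ \min(K,\lfloor|w|/\varepsilon\rfloor)\big).$$
Lengths that differ by at most $10R$ give weights that differ by at most $\kappa$. A *record* is a pair $(\xi,g)$, where $\xi$ is a sequence of at most $n$ entries and $g\in M$.

Let $\xi$ be a sequence of at most $n+\kappa$ entries. An *$(i,b)$-edit* of $\xi$ is obtained in two steps:

1. Replace a factor $\xi_{i+1}\cdots\xi_j$, with $i<j\le i+\kappa$, by at most $\kappa$ entries. Each new weight must be within $\kappa$ of $0$, of $b$, or of the weight of $\xi_j$.
2. Truncate to at most $n$ entries.

For fixed $\xi,i,b$, at most $k$ records have such an edit as their sequence.

For every such $\xi$, every $g\in M$ and every $v\in V$, we form tasks for a function $f$ from records to $V$. The centre is $(\xi|_n,g)$, where $\xi|_n$ is the truncation. The requirement at $(\xi',g')$ is
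$$vg'+f(\xi',g')=vg+f(\xi|_n,g).\tag{3}$$
There are two kinds of task.

- **Dense task**, when $\xi$ has at least $n$ entries. There is one petal for each $i=0,2\kappa,\dots,2\kappa(m-1)$. It consists of the records whose sequence is an $(i,0)$-edit that first disagrees with $\xi$ at an index in $(i,i+\kappa]$.
- **Sparse task**, for each $i<n$ such that $\xi_{i+1}$ has weight $K$. There is one petal for each $b=3\kappa,6\kappa,\dots,3\kappa m$. It consists of the records whose sequence is an $(i,b)$-edit with $(i+1)$-st weight within $\kappa$ of $b$.

In both cases the petals are disjoint and avoid the centre.

A record occurs in at most $|V|(\kappa m|M|)^{O(\kappa)}$ tasks. To recover $\xi$ from an edit, it suffices to give $i$, $j$, the number of inserted entries, the removed entries, and the at most $2\kappa$ entries lost by truncation.

So Lemma 2 applies for a small value of $m$, which we fix. Let $\mathcal F$ be the set of functions solving all these tasks. Then $|\mathcal F|$ is small, and
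$$\text{any values prescribed on at most }k\text{ records are taken by some }f\in\mathcal F.\tag{4}$$

### 4.2 Tags and clocks

Let $\mathcal C$ be a set of $|\mathcal F|+8000$ colours, and take $N$ from Lemma 5. Let $\Sigma$ be the set of surjections $\mathcal C\to\mathcal F$. Put
$$r_{\max}=2K(n+1),\qquad Z=(r_{\max}+2)\Lambda .$$
A *tag* is a tuple $\tau=(r,v,\eta,\delta,j,\mu)$, where:

- $1\le r\le r_{\max}$, $0\le\delta\le Z/\varepsilon$ and $1\le j\le N$ are integers;
- $v\in V$ and $\mu\in M\cup\{\bot\}$;
- $\eta$ is a sequence of at most $Z/\ell$ entries.

The number of tags is small.

Apply Theorem B twice to the set of tags and to $\Sigma$. We obtain clocks $(d_\iota,h_\iota,P^\iota_\tau,Q^\iota_F)$ for $\iota=0,1$, with $d_0,d_1,q$ pairwise coprime. Put $d=d_0d_1$.

Define $B_j=30qd^2D_j+1$ recursively, and take $\chi_0,\chi_1$ from Lemma 5. Note that $D_j\equiv1\pmod{qd}$.

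The number $D$ is small. **Fix $\ell$ so large that $D<\varepsilon$.** No later choice affects any of these parameters.

### 4.3 The initial segment and the coarse scale

Let $Z_0>2Z$ be a multiple of $D$.

Let $U$ be the $\mathbb F_2$-vector space with basis the *set* $V$. Every map $V\to V$ induces a linear map of $U$. In particular, $M$ acts on $U$.

Apply Lemma 2 on $M^\nu$, with punctured coordinate lines as petals. For large $\nu$ it gives $\theta:M^\nu\to U$ such that, for every $u\in U$ and $\mathbf g\in M^\nu$, the function
$$(g_1,\dots,g_\nu)\longmapsto ug_1\cdots g_\nu+\theta(g_1,\dots,g_\nu)\tag{5}$$
is constant on some coordinate line through $\mathbf g$. (Each point occurs in only $O(\nu)$ tasks.)

Take an interval $[0,W)$ divided into $\nu$ long *blocks*. Inside block $i$, reserve one position for each tuple $(u,g_1,\dots,g_{i-1})$. Do this so that any two reserved positions are more than $2Z_0$ apart.

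Let $L>W+3Z_0+D^2$ be a power of two. Call its markers *coarse*, and take their window radius $R'\ge6L$. An *anchor* is a position $(q+6)L$ to the left of a coarse marker. Put $J=(q+6)L+R'$. Whether $\rho$ is an anchor depends only on the letters in $[\rho-R',\rho+J)$.

Tile each interval $[\rho^-,\rho)$ between consecutive anchors by fewer than $D$ tiles of length $D-1$, followed by tiles of length $D$. There is exactly one way to do this. Before a first anchor or after a last one, use only tiles of length $D$. Then $\langle y\rangle$ is determined by the first anchor after $y$ and by the anchor in $(y-D^2,y]$, if there is one.

### 4.4 Episodes and their maps

For a word starting at position $0$, define its *source* $z$ and its *probe* $y$ by
$$z=W+R,\qquad y=z+2Z+D^2+R' .$$
The word $e$ is an *episode* if $|e|=\rho+J$, where $\rho$ is the first anchor greater than $y$. The anchors in $(y,\rho]$ are determined by $e$ itself. So the episodes form a prefix code $E$.

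The episode has *kind* $\iota=0$ if $\rho-y\le Z_0$, and kind $\iota=1$ otherwise. Put $\beta=|e|$ for kind $0$ and $\beta=\rho$ for kind $1$.

Its *points* are $z$, the fine markers in $[z+\ell,\rho-\ell]$, and $\rho$. The factors between consecutive points are its *gaps*; each has length at least $\ell$. Its *trace* is the sequence of entries of its gaps. Define
$$\operatorname{rec}(e)=\big(\text{trace}|_n,\ \varphi(e[z,\beta))\big),\qquad f_e=\big(h_\iota(y-\rho)\big)\big(\chi_\iota\langle y\rangle\big)\in\mathcal F .$$
Thus the clock supplies a surjection $\mathcal C\to\mathcal F$, which we evaluate at the colour of the probe. Finally, set
$$\Psi_e(v)=\big(v\cdot e[0,\beta)+f_e(\operatorname{rec}(e))\big)\cdot e[\beta,|e|).$$
This is an affine map of $V$ with linear part $\varphi(e)$.

Call $e$ *idle* if either

- it has kind $0$, or
- there is an anchor in $(y-Z,y]$ and $\rho\le2y+J+Z_0$.

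The set $I$ of idle episodes is **finite**.

Being an episode, being idle, $f_e$ and $\operatorname{rec}(e)$ are all unaffected by changing the first $W$ letters. In particular,
$$\Psi_e(v)=\Psi'_e(v\cdot e[0,W)),$$
where the map $\Psi'_e$ depends only on $e[W,|e|)$.

**Lemma 6.** *Each of the following is a finite union of languages $x\zeta^*x'$, with $x,\zeta,x'$ words:*

- *the set of episodes with a given map $\Psi_e$;*
- *the set of words with no prefix in $E$ and a given value of $\varphi$.*

*Proof.* Such a word has no coarse marker except within a bounded distance of its ends. By Lemma 3(4) it has the form $x\zeta^ix'$ with $x,\zeta,x'$ of bounded length. Fix these three words. It suffices to show that all relevant data are ultimately periodic in $i$.

For large $i$, the markers near each end form a fixed pattern, and those in the middle form a periodic one. So being an episode, the kind, and having no prefix in $E$ are ultimately constant. The monoid products and the residue of $\rho$ modulo $dD$ are ultimately periodic. Hence so is $f_e$.

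If the periodic middle contains fine markers, the first $n$ entries of the trace are ultimately constant. Otherwise one gap covers the middle. It has weight $K$ and an ultimately periodic product, and the other entries are ultimately constant. ∎

## 5. Sequences of idle episodes

**Proposition 7.** *The languages $I^*_{v,v'}$ for the maps $\Psi_e$ have expressions in which stars are applied only to finite sets.*

*Proof.* For $e\in I$, let $\mathbf g(e)=(g_1,\dots,g_\nu)$ be the products of its blocks. Define an affine map of $U$ by
$$\Theta_e(u)=\Psi'_e\big(ug_1\cdots g_\nu+\theta(\mathbf g(e))\big),$$
where $\Psi'_e$ acts linearly on $U$. The linear part of $\Theta_e$ is the map induced by $\Psi_e$.

Let $X_u$ consist of the words whose length is the position reserved for some $(u,g_1,\dots,g_{i-1})$, and whose first $i-1$ blocks have these products.

Let $Y_{u'}$ consist of the suffixes $e[p,|e|)$ of idle episodes such that, for some $u$ and $i$:

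- $e[0,p)\in X_u$ and $p$ lies in block $i$;
- the function (5) is constant on the $i$-th coordinate line through $\mathbf g(e)$;
- $\Theta_e(u)=u'$.

These sets are finite. By the choice of $\theta$, every $e\in I$ lies in $X_uY_{\Theta_e(u)}$ for every $u$.

To check (S), let $x\in X_{\tilde u}$, and let $w=e[p,|e|)$ be as above. Suppose that $xw$ is a prefix of a word of $I^*$.

Every idle episode has an anchor within $Z_0$ of its probe, whose window avoids the first $W$ letters. So the ambient word has an anchor within $Z_0$ of $y$, coming from its first episode. It also has an anchor within $Z_0$ of $y+|x|-p$, coming from $w$. These anchors are less than $L$ apart, so they coincide.

Hence $\big||x|-p\big|\le2Z_0$, which forces $|x|=p$ and $\tilde u=u$. Now $xw$ differs from $e$ only in its first $W$ letters, so it is idle. Its block products agree with those of $e$ except possibly in block $i$. Therefore $\Theta_{xw}(u)=u'$.

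Apply Lemma 1 to the code $I$, with the empty set as the distinguished subset. Then apply (1) to the basis vectors $v,v'$ of $U$. ∎

## 6. Every other episode can be cut

A word $x$ of length $t$ may have a *phase point* $t^*$, defined as follows. Suppose that its last $2\ell$ letters have least period $\pi<\ell$. Then $t^*$ is the unique position in $(t-\pi,t]$ for which $x[t^*-\pi,t^*)$ is the lexicographically least conjugate of $x[t-\pi,t)$. Otherwise $t^*$ is undefined.

The interval $[a,a+\varepsilon)$ with $a=z+r\Lambda$ is *slot $r$*. Let $p^-$ be the last point at or before $a-R$. The points up to $p^-$ are determined by the letters before $a$.

A tag $\tau=(r,v,\eta,\delta,j,\mu)$ *fits* a pair $(x,v_0)\in A^*\times V$ if, with $t=|x|$:

1. $t=a+iD_j$ for some $0\le i\le B_j/10$, so that $t$ lies in slot $r$;
2. $v=v_0\cdot x[0,z)$;
3. $\eta$ is the sequence of entries from $z$ to $p^-$, and $\delta=\lfloor(a-p^-)/\varepsilon\rfloor$;
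4. either $\mu=\bot$, or $t^*$ is defined and $\mu=\varphi(x[p^-,t^*))$;
5. $t-z\bmod d_\iota$ lies in $P^\iota_\tau$ for both $\iota=0,1$.

Let $X_{v_0}$ be the finite set of words $x$ such that some tag fits $(x,v_0)$. Define
$$Y_{v_1}=\bigcap_{v_0}\ \bigcap_{x\in X_{v_0}}x^{-1}\{w\in E\cup E^2:\Psi_w(v_0)=v_1\}.\tag{6}$$
Condition (S) holds by definition. By Lemma 6, $Y_{v_1}$ has an expression whose stars are applied only to single words. It remains to prove (C).

**Proposition 8.** *If $e\in E\setminus I$ and $v_0\in V$, then $e\in X_{v_0}Y_{\Psi_e(v_0)}$.*

*Proof.* The episode $e$ has kind $1$. Let $\rho$ be its anchor, and put $f=f_e$ and $v=v_0\cdot e[0,z)$.

Given a position $t$ in a slot, a *rival* is a word $x'e[t,|e|)$, together with a state $v_0'$ and a tag $\tau'$ fitting $(x',v'_0)$. We must find $t$ such that $e[0,t)\in X_{v_0}$ and every rival lies in $E\cup E^2$ and sends $v_0'$ to $\Psi_e(v_0)$.

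Number the positions of a rival so that its suffix occupies the same positions as in $e$. Its source $z'$ and probe $y'$ then satisfy
$$y'-y=z'-z,\qquad |y'-y|<Z.$$
Since $t<z+Z$, the rival and $e$ have the same anchors beyond $y-Z-D^2$. In particular they give the same value to $\langle y'\rangle$.

**Step 1: the output each rival must produce.** Put $\rho_1=\rho$. Let $\rho_0$ be the anchor in $(y-Z,y]$ if there is one, and let $\rho_0=\rho$ otherwise.

We have $\rho-y>Z_0>2Z$ and $L>Z_0+2Z$. It follows that every rival begins with an episode, and that this episode has anchor $\rho_\iota$ if it has kind $\iota$. By the kind, trace, record and correction function of a rival we mean those of its first episode. If the kind is $0$, then $y'$ and $y$ lie in different tiles, because $[\rho_0-Z_0,\rho_0)$ is a union of tiles that contains $y'$ but not $y$.

Put $u_1=v\cdot e[z,\rho)+f(\operatorname{rec}(e))$. If $\rho_0=\rho$, put $u_0=\Psi_e(v_0)$.

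Suppose instead that $\rho_0\ne\rho$. Since $e$ is not idle, $\rho>2y+J+Z_0$. Hence
$$e'=e[\rho_0+J,|e|)$$
is an episode of kind $1$ with anchor $\rho$. By Lemma 3(4), the word $e[\rho_0+J,\rho+qL)$ has a period $\pi<L$.

Put $\zeta=e[\rho,\rho+\pi)$. Then $e[\rho,|e|)$ begins with $\zeta^q$, and $e[\rho_0+J,\rho)$ is a suffix of a power of $\zeta^q$. Since $\varphi(\zeta^q)$ is idempotent,
$$V\cdot e[\rho,|e|)\subseteq V\cdot e'.$$
Both $\Psi_e(v_0)$ and $\Psi_{e'}(0)$ lie in the left-hand space. So we can choose $u_0$ with $\Psi_{e'}(u_0)=\Psi_e(v_0)$.

Consider a rival of kind $\iota$, with state $v'$ in its tag, record $(\xi',g')$ and correction function $f'$. Call it *correct* if
$$v'g'+f'(\xi',g')=u_\iota .$$
By the choice of $u_0$ and $u_1$, a correct rival lies in $E\cup E^2$ and sends $v'_0$ to $\Psi_e(v_0)$. We will make all rivals correct.

**Step 2: a tag leaves few possible records.** Fix a slot $[a,a+\varepsilon)$ of $e$, and let $t$ be any position in it. Consider a rival of kind $\iota$ with tag $\tau'=(r',v',\eta',\delta',j',\mu')$. Its own slot starts less than $\varepsilon$ from $a$.

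Its trace up to its point $p^-$ is $\eta'$. Let $p^+$ be its first point at or after $a+\varepsilon+R$. The point $p^+$ and the trace after it are determined by $e$, $a$ and $\iota$.

Call the part of the trace between $p^-$ and $p^+$ the *middle*. Points strictly between $p^-$ and $p^+$ lie within $R+\varepsilon$ of $a$. So the middle has at most $2C+2$ entries. With $\delta^+=\lfloor(p^+-a)/\varepsilon\rfloor$, each of its weights is within $\kappa$ of one of
$$0,\qquad\min(K,\delta'),\qquad\min(K,\delta^+),\qquad\min(K,\delta'+\delta^+).$$
Thus, given the slot, $\iota$, $\eta'$ and $\delta'$, there are at most $k$ possible records.

By (4) there is $f_{\tau',\iota}\in\mathcal F$ such that every rival with tag $\tau'$, kind $\iota$ and correction function $f_{\tau',\iota}$ is correct. We choose it to depend on $\tau'$ only through $(v',\eta',\delta')$. It does not depend on the position of $t$ in the slot.

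**Step 3: choosing the slot.** A *twin* is a rival of kind $1$ that has the same tag as the one we use for $(e[0,t),v_0)$. We choose the slot so that every twin with correction function $f$ is correct.

The trace of a twin differs from that of $e$ only in the middle. The two words have the same $p^+$. Since they have the same $\delta$, their points $p^-$ are less than $2\varepsilon$ apart. If the middles agree, then the traces agree, so the records agree and the twin is correct.

Let $p_0=z<p_1<\cdots$ be the points of $e$. We use the tasks formed from the first $n+\kappa$ entries of its trace, the product $\varphi(e[z,\rho))$, and the vector $v$.

*Dense case: none of the first $n$ gaps has length at least $2K\varepsilon$.* There are more than $n$ gaps, since $\rho-z>Z$. Let $i$ index a petal on which $f$ solves the dense task. Choose the first slot with $a\ge p_i+R$. Its number is at most $r_{\max}$, and
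$$p_i\le p^-\le a<p_i+5R .$$

For a twin, neither middle can be a proper prefix of the other. Suppose it were. Every entry of the shorter middle would be a non-final entry of the longer one, and so would have weight less than $K$. Corresponding gaps would then differ in length by less than $\varepsilon$. The longer middle has an extra gap of length at least $\ell$. So the total lengths would differ by at least
$$\ell-(2C+2)\varepsilon>2\varepsilon,$$
which is impossible.

Hence unequal middles first disagree at an index belonging to both. This index lies in $(i,i+\kappa]$. In both words there are at most $\kappa$ gaps from the $(i+1)$-st gap to $p^+$. All but the last have length at most $10R$, and the last ones differ in length by at most $10R$. So the twin's truncated trace is an $(i,0)$-edit, and its record lies in the chosen petal. By (3) the twin is correct. In this case we will take $\mu=\bot$.

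*Sparse case: some gap $[p_i,p_{i+1})$ with $i<n$ has length at least $2K\varepsilon$.* Take the first such gap. Let $b$ index a petal on which $f$ solves the corresponding sparse task. Choose the first slot with $a\ge p_i+b\varepsilon$. Its number is at most $r_{\max}$, and
$$a-p_i>100R,\qquad p_{i+1}-a\ge(K+\kappa)\varepsilon .$$
So the middle of $e$ is this single gap. In this case we will take $\mu\ne\bot$.

Suppose a twin's middle has several entries. Then its first weight is within $\kappa$ of $b$, its last weight is $K$, and the others are at most $\kappa$. Its record lies in the chosen petal, so it is correct by (3).

Suppose a twin's middle has one entry. That entry has weight $K$. Neither word has a fine marker within $10\ell$ of $t$. By Lemma 3(4), both have a period less than $\ell$ on $[t-5\ell,t+5\ell)$. They agree to the right of $t$, so they agree on this whole interval and have the same phase point $t^*$. In both words the product of the middle gap is therefore $\mu\,\varphi(e[t^*,p_{i+1}))$. The middles agree, and the twin is correct.

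**Step 4: completing the tag.** The slot fixes the components $r,v,\eta,\delta$ of our tag $\tau$. It therefore fixes $f_{\tau,0}$. Put
$$s_\iota=h_\iota(y-\rho_\iota)\in\Sigma,$$
so that $f=s_1(\chi_1\langle y\rangle)$. Since $s_0$ is surjective, there is a colour $c$ with $s_0(c)=f_{\tau,0}$. Choose $j$ by Lemma 5(b) for $y$ and $c$.

Put $t_i=a+iD_j$ for $0\le i\le B_j/10$. We choose $\mu$ so that the positions $t_i$ satisfying condition 4 cover all residues modulo $d$. Note that $t_i\equiv a+i\pmod d$. In the dense case, $\mu=\bot$ works.

In the sparse case, the slot and the $2\ell$ letters before it lie in a stretch of least period $\pi<\ell$. So $t_i^*=t_0^*+k_i\pi$ for a nondecreasing sequence $k_i$, and
$$\varphi(e[p^-,t_i^*))=\varphi(e[p^-,t_0^*))\,g^{k_i}$$
for a fixed $g\in M$.

- If $\pi>2dD_j$, then $k_i$ changes at most once for $0\le i<2d$. So it is constant on $d$ consecutive indices, and we take the corresponding product as $\mu$.
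- If $\pi\le2dD_j$, use $k_{i+d\pi}=k_i+dD_j$, where $dD_j$ is coprime to $q$. Each residue class modulo $d$ contains an index $i\le d+qd\pi\le B_j/10$ for which $k_i$ is a positive multiple of $q$. We take $\mu=\varphi(e[p^-,t_0^*))\,g^q$.

The tag $\tau$ is now fixed.

**Step 5: choosing the cut.** Whichever $t_i$ is chosen, a rival with tag $\tau'$ has its probe in
$$y+(r-r')\Lambda+S_j+S_{j'} .$$
By Lemma 5(a), $\chi_\iota\langle\cdot\rangle$ takes at most $8000$ colours on this set. For $\tau'\ne\tau$, choose a surjection $F_\iota(\tau')\in\Sigma$ that sends all these colours to $f_{\tau',\iota}$. This is possible because $|\mathcal C|=|\mathcal F|+8000$. Put $F_\iota(\tau)=s_\iota$.

By Theorem B, $y-\rho_\iota\in Q^\iota_{F_\iota}-P^\iota_\tau$. By Step 4 and the Chinese remainder theorem, there is $t=t_i$ satisfying condition 4 such that, for both values of $\iota$,
$$t-z\in P^\iota_\tau\qquad\text{and}\qquad y-\rho_\iota+(t-z)\in Q^\iota_{F_\iota}\pmod{d_\iota}.$$
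Then $\tau$ fits $(e[0,t),v_0)$, so $e[0,t)\in X_{v_0}$.

Take any rival, with tag $\tau'$ and kind $\iota$. We have
$$y'-\rho_\iota=\big(y-\rho_\iota+(t-z)\big)-(t-z')\in Q^\iota_{F_\iota}-P^\iota_{\tau'},$$
so $h_\iota(y'-\rho_\iota)=F_\iota(\tau')$. There are three cases.

- If $\tau'\ne\tau$, its correction function is $f_{\tau',\iota}$. It is correct by Step 2.
- If $\tau'=\tau$ and $\iota=0$, then $y'\in y+S_j$ lies outside the tile of $y$. Its correction function is $s_0(c)=f_{\tau,0}$. It is correct by Step 2.
- If $\tau'=\tau$ and $\iota=1$, then $\chi_1\langle y'\rangle=\chi_1\langle y\rangle$. It is a twin with correction function $f$, and is correct by Step 3.

Thus $e[t,|e|)\in Y_{\Psi_e(v_0)}$. ∎

## 7. Proof of Theorem A

Apply Lemma 1 to $E$, $I$, the maps $\Psi_e$, and the languages $X_v,Y_v$ of §6. Condition (S) follows from (6), and condition (C) is Proposition 8.

The sets $X_v$ are finite. By Lemma 6 and Proposition 7, the languages $E$, $Y_v$ and $I^*_{v,v'}$ have expressions in which stars are applied only to finite sets. Lemma 1 puts just one further star above them. So every $E^*_{v,v'}$ has an expression of the form required in Theorem A.

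The linear part of $\Psi_w$ is $\varphi(w)$, and $M$ acts faithfully on $V$. By (1), every language $E^*\cap\varphi^{-1}(g)$ also has such an expression.

Let $T$ be the set of words with no prefix in $E$. Every word lies in $E^*T$, so
$$\varphi^{-1}(g)=\bigcup_{g_1g_2=g}\big(E^*\cap\varphi^{-1}(g_1)\big)\big(T\cap\varphi^{-1}(g_2)\big).$$
The second factors have height at most one by Lemma 6. Every regular language is a finite union of sets $\varphi^{-1}(g)$ for a suitable $\varphi$, which completes the proof. ∎
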